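\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,enumitem}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}{Setup}
\newcommand{\s}{\subseteq}
\newcommand{\rest}{\mathbin\upharpoonright}
\newcommand{\Pk}{\mathcal P(\kappa)}
\newcommand{\Hk}{H_{\kappa^+}}
\newcommand{\A}{\mathfrak A}
\newcommand{\M}{\mathcal M}
\newcommand{\Can}{\mathsf{Can}}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\Col}{Col}

\title[Partition properties at singular cardinals]{Partition properties and generic absoluteness at singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

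\begin{document}
\begin{abstract}
Let $\kappa$ be a strong limit cardinal of countable cofinality. We prove that if there is a supercompact cardinal below $\kappa$, or if $I_0(\kappa)$ holds, then $L(\Pk)$ satisfies $\kappa^+\to(\kappa^+)^\alpha_\kappa$ for all countable $\alpha$, and its $\omega$-club filter on $\kappa^+$ is an ultrafilter. These are the singular analogues of theorems of Martin and Solovay about $\omega_1$ under determinacy, and they settle a problem left open by Woodin. We also show that, above a supercompact cardinal, $\Sigma$-Prikry forcing cannot change the theory of $L(\Pk)$.
\end{abstract}
\maketitle

\section{Introduction}

Under the \emph{Axiom of Determinacy}, $\omega_1$ is a large cardinal in a very strong sense. Solovay showed that its club filter is an ultrafilter, and Martin that it satisfies partition relations with infinite exponents (see \cite[\S28]{Kan}). Recall that $\lambda\to(\lambda)^\alpha_\gamma$ says that every coloring of the increasing $\alpha$-sequences from $\lambda$ with $\gamma$ colors is constant on the sequences from some set of size $\lambda$. For infinite $\alpha$ this contradicts the Axiom of Choice, so its natural home is an inner model such as $L(\mathbb R)$. Large cardinals imply that $L(\mathbb R)$ satisfies these relations, and also that set forcing cannot change its theory \cite{Lar}.

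\smallskip

Woodin \cite{Woo} discovered that $L(V_{\kappa+1})$ behaves similarly under $I_0(\kappa)$, the assertion that this model has an elementary self-embedding with critical point below $\kappa$. Here $\kappa$ has countable cofinality and $\kappa^+$ takes the place of $\omega_1$. He proved that $\kappa^+$ is measurable in $L(V_{\kappa+1})$, but the analogues of the theorems of Solovay and Martin were obtained only in part; see the surveys \cite{Cra17,Dim}. Woodin found homogeneous sets of any \emph{countable} order type, for colorings in an initial segment of the model, and $\kappa^+\to(\kappa^+)^\alpha_\kappa$ for countable $\alpha$ was left open. Cramer \cite{Cra15} proved, from a mild strengthening of $I_0$, that $L(V_{\kappa+1})$ contains no two disjoint sets of ordinals of countable cofinality that are stationary in $\kappa^+$ in the sense of $V$. That result yields clubs of $V$, which need not belong to $L(V_{\kappa+1})$.

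\smallskip

More recently, Dimonte, Poveda and Thei \cite{DPT} used supercompactness and $\Sigma$-Prikry forcing to build a singular Solovay model, in which the sets in $L(V_{\kappa+1})$ have the perfect set and Baire properties. Poveda and Thei \cite{PT} studied its combinatorics and found there infinite homogeneous sets for definable colorings of $[\kappa]^\omega$. This raises the question of how much of the determinacy picture follows from supercompactness, and whether any forcing is needed.

Say that an increasing sequence $s$ of ordinals has the \emph{correct type} if every $s(i)$ has cofinality $\omega$ and exceeds $\sup_{i'<i}s(i')$. Our first result is the following.

\begin{mainthm}\label{main1}
Let $\kappa$ be a strong limit cardinal of countable cofinality above a supercompact cardinal. Then the following holds in $L(\Pk)$:
\begin{itemize}
\item[$(*)_\kappa$] For every $\alpha<\omega_1$ and $\mathbf c\colon[\kappa^+]^\alpha\to\kappa$ there is a club $C\s\kappa^+$ such that $\mathbf c$ is constant on the sequences from $C$ of the correct type.
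\end{itemize}
In particular, in $L(\Pk)$ the $\omega$-club filter on $\kappa^+$ is an ultrafilter and $\kappa^+\to(\kappa^+)^\alpha_\kappa$ holds for all $\alpha<\omega_1$.
\end{mainthm}

For the last assertion, use the $\omega\cdot(\zeta+1)$-th elements of $C$, for $\zeta<\kappa^+$. The exponent $\omega_1$ is impossible (Proposition~\ref{optimal}). The theorem transfers to Woodin's setting, where it solves his problem, and to the first singular cardinal.

\begin{mainthm}\label{main2}\hfill
\begin{enumerate}
\item If $I_0(\kappa)$ holds, then $L(V_{\kappa+1})$ satisfies $(*)_\kappa$.
\item Relative to a supercompact cardinal, it is consistent with $\mathsf{ZFC}$ that $\aleph_\omega$ is a strong limit and $L(\mathcal P(\aleph_\omega))$ satisfies $(*)_{\aleph_\omega}$.
\end{enumerate}
\end{mainthm}

The third result concerns \emph{$\kappa$-good} forcings (Definition~\ref{goodforcing}), a class containing all $\Sigma$-Prikry forcings with $\sup(\Sigma)=\kappa$.

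\begin{mainthm}\label{main3}
Let $\kappa$ be as in Main Theorem~\ref{main1} and let $G$ be generic for a $\kappa$-good forcing. Then there is an elementary embedding of $L(\Pk)^V$ into $L(\Pk)^{V[G]}$ that fixes every subset of $\kappa$.
\end{mainthm}

Thus the diagonal forcing of \cite{DPT} does not change the theory of $L(V_{\kappa+1})$. Earlier generic absoluteness theorems at singular cardinals, due to Woodin and Cramer, assume $I_0$ and concern extensions of an iterate of $L(V_{\kappa+1})$; see \cite{Woo,Cra17}.

\smallskip

The proofs rest on a representation of the sets in $L(\Pk)$ by towers of measures. It is modelled on weakly homogeneous trees and on Woodin's $\mathbb U(j)$-representations (see also \cite{DM}). We obtain it by a sandwich argument in the style of Keisler; related chains of ultrapowers appear in Shelah's \cite{She}. We also borrow the Martin--Solovay tree, the Kunen--Martin rank argument, Martin's integration of strategies, and Solovay's game. Determinacy is not available on $\kappa$, so we play Solovay's game after collapsing $\kappa$ to $\omega$. The use of decompositions into $2^{\aleph_0}$ pieces in \S\ref{club} was suggested by Shelah's pcf theory without choice \cite{She2}.

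\smallskip

The paper is organized as follows. In \S\ref{prelim} we fix notation and list the results we quote. The representation theorem is proved in \S\ref{tools} and the partition theorem in \S\ref{partition}. Main Theorems~\ref{main2} and~\ref{main3} are derived in \S\ref{applications}.

\section{Preliminaries and notation}\label{prelim}

\begin{setup}\label{setup1}
$\kappa$ is a strong limit cardinal, $\vec\kappa=\langle\kappa_n\mid n<\omega\rangle$ is an increasing sequence of cardinals cofinal in $\kappa$, and $\delta<\kappa_0$ is supercompact. We write $N:=L(\Pk)=L(\Hk)$.
\end{setup}

For $x\s\kappa$ put $x|n:=x\cap\kappa_n$, and extend this to tuples coordinatewise. Tuples of ordinals are coded by G\"odel pairing. We often use the absoluteness of well-foundedness: a tree with an infinite branch in a forcing extension has one in the ground model.

\subsection{Sharps}
Since there is a supercompact cardinal, every set has a sharp. We regard $\Hk^\#$ as a subset of $\Hk$ and put
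$$\A:=(\Hk,\in,\vec\kappa,\Hk^\#).$$
The following facts are proved exactly as for $\mathbb R^\#$ (see \cite{Sol}).

\begin{fact}\label{sharps}\hfill
\begin{enumerate}
\item Every subset of $\Hk$ in $N$ is definable over $\A$ with parameters.
\item If an elementary substructure of $\A$ collapses to a transitive set $Y$, then its predicate collapses to $Y^\#$.
\item ``$S=\Hk^\#$'' is expressed, provably in $\mathsf{ZFC}$, by a fixed first-order theory of $(\Hk,\in,S)$.
\end{enumerate}
\end{fact}

\subsection{Trees and towers}
A \emph{tree on $\Pk^k\times Z$} is a set $T$ of pairs $(s,u)$, with $s\in\mathcal P(\kappa_n)^k$ and $u\in Z^n$ for some $n$, such that $(s|m,u\rest m)\in T$ for all $m\le n$. We put $T_{x,n}:=\{u\in Z^n\mid (x|n,u)\in T\}$, and let $p[T]$ be the set of $x$ for which some $b\in Z^\omega$ satisfies $b\rest n\in T_{x,n}$ for all $n$.

A \emph{tower} is a sequence $\langle\nu_n\mid n<\omega\rangle$, where $\nu_n$ is an ultrafilter on $Z^n$ and $\nu_{n+1}$ projects to $\nu_n$. It is \emph{countably complete} if for all $E_n\in\nu_n$ there is $b\in Z^\omega$ with $b\rest n\in E_n$ for every $n$. We call $b$ a \emph{thread} through the sets $E_n$.

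\begin{definition}
$T$ is \emph{$\eta$-weakly homogeneous} if there are sets $\M_n$, each consisting of fewer than $\kappa$ many $\eta$-complete ultrafilters on $Z^n$, such that for every $x\in p[T]$ some countably complete tower $\vec\nu\in\prod_n\M_n$ has $T_{x,n}\in\nu_n$ for all $n$. In that case we also call $p[T]$ $\eta$-weakly homogeneous.
\end{definition}

We always discard the ultrafilters that occur in no countably complete tower in $\prod_n\M_n$. The obvious trees for finite unions, sections, projections, and preimages under coordinate maps of such sets are again $\eta$-weakly homogeneous. So is the obvious tree for a \emph{closed} set, that is, one of the form $\{x\mid\forall n\ x|n\in S_n\}$.

After forcing with a poset of size ${<}\eta$, an $\eta$-complete ultrafilter generates an $\eta$-complete ultrafilter, and every ordinal-valued function agrees almost everywhere with one from $V$ (L\'evy--Solovay). Moreover, countably complete towers of such ultrafilters stay countably complete.

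\subsection{Three quoted theorems}

\begin{fact}[Martin, Martin--Steel \cite{MS}; see \cite{Ste}]\label{MS}
Let $\eta$ be above infinitely many Woodin cardinals. Consider finitely many sets of reals, each coding the countably complete towers from a countable family of $\eta$-complete ultrafilters. Then every set of reals projective in them is determined.
\end{fact}

\begin{fact}[Woodin; see \cite{Lar}]\label{tower}
Let $\delta_0$ be Woodin and let $G$ be generic for the countable stationary tower $\mathbb Q_{<\delta_0}$, a poset of size $\delta_0$. Then $\omega_1^{V[G]}=\delta_0$, and the generic ultrapower $i\colon V\to M_G$ is transitive and closed under $\omega$-sequences in $V[G]$.
\end{fact}

Let $\Theta$ be the supremum of the ordinals onto which $V_{\kappa+1}$ can be mapped in $L(V_{\kappa+1})$.

\begin{fact}[Inverse limit reflection; Cramer \cite{Cra15}]\label{cramer}
Assume $I_0(\kappa)$. For cofinally many $\eta<\Theta$ there are $\bar\eta,\bar\kappa<\kappa$ and an elementary embedding $L_{\bar\eta}(V_{\bar\kappa+1})\to L_\eta(V_{\kappa+1})$, where $\bar\kappa$ is a limit of critical points of elementary embeddings $V_\kappa\to V_\kappa$.
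\end{fact}

\section{The tool box}\label{tools}

\subsection{The alternation lemma}
Let $W^m$ denote the Fubini power of an ultrafilter $W$, with the first coordinate quantified outermost.

\begin{lemma}[Alternation]\label{alternation}
Let $W$ be an ultrafilter on a set $S$, let $|K|<\kappa$ and let $n<\omega$. For $F\colon S^{n+1}\to K$ let $W_F$ be the image of $W^{2n+1}$ under
$$(\rho_0,\sigma_0,\dots,\rho_{n-1},\sigma_{n-1},\rho_n)\mapsto(\sigma_0,\dots,\sigma_{n-1},F(\rho_0,\dots,\rho_n)).$$
Then there are fewer than $\kappa$ ultrafilters of the form $W_F$.
\end{lemma}
\begin{proof}
We use induction on $n$, for all $K$ at once. The set $K'$ of ultrafilters on $K$ has size ${<}\kappa$, which settles the case $n=0$. For $n>0$ let $F'(\rho_0,\dots,\rho_{n-1})\in K'$ be the image of $W$ under $F(\rho_0,\dots,\rho_{n-1},\cdot)$. Given $E\s S^n\times K$, with sections $E_{\vec\sigma}\s K$, put
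$$E':=\{(\sigma_0,\dots,\sigma_{n-2},U)\in S^{n-1}\times K'\mid E_{\vec\sigma}\in U\text{ for $W$-almost all }\sigma_{n-1}\}.$$
Then $E\in W_F$ if and only if $E'\in W_{F'}$. So $W_{F'}$ determines $W_F$, and the induction hypothesis applies.
\end{proof}

\subsection{The sandwich lemma}
Let $S$ be the set of elementary substructures of $\A$ that have size ${<}\delta$ and are closed under $\omega$-sequences. For $\rho\in S$ let $c_\rho\colon\rho\to\A_\rho$ be the transitive collapse. Write $H^i:=H_{\kappa_i^+}$.

A \emph{ladder of length $n$} for $x\in\Pk^k$ is a chain
$$\rho_0\s\sigma_0\s\rho_1\s\dots\s\sigma_{n-1}\s\rho_n$$
in $S$ with $x\in\rho_0$. Writing $c:=c_{\rho_n}$, its \emph{trace} is $u=\langle u_i\mid i<n\rangle$, where
$$u_i:=\big(\A_{\rho_n},\ c(x),\ \sigma_i,\ c``\rho_i,\ c\rest(\sigma_i\cap H^i)\big).$$
For $A\s\Pk^k$ let $T_A$ consist of all $(x|n,u)$ such that $x\in A$ and $u$ is the trace of a ladder of length $n$ for $x$. This is a tree: to shorten a trace, delete pairs $\rho_i,\sigma_i$ and keep the top model.

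\begin{lemma}[Sandwich]\label{sandwich}
Let $A$ be definable over $\A$ without parameters. Suppose that $(x|n,u\rest n)\in T_A$ for all $n$, where $u_i=(\mathfrak C,z,\sigma_i,\tau_i,e_i)$, and that $x\in\sigma_0$. Then $x\in A$.
\end{lemma}
\begin{proof}
Each $u\rest n$ is the trace of a ladder for some $x'\in A$ with $x'|n=x|n$. These ladders may vary with $n$, but they show the following. The entries $\mathfrak C$ and $z$ do not depend on $i$, $z\in\tau_0$, and $z$ satisfies the definition of $A$ in $\mathfrak C$. The $\sigma_i$ and the $\tau_i$ form chains of elementary substructures of $\A$ and $\mathfrak C$ respectively, all closed under $\omega$-sequences. Call their unions $\sigma$ and $\tau$. The map $e:=\bigcup_ie_i$ is an $\in$-isomorphism of $\sigma\cap H_\kappa$ onto $\tau\cap H_\kappa^{\mathfrak C}$, it sends $\kappa_n$ to $\kappa_n^{\mathfrak C}$ and $x|n$ to $(z|n)^{\mathfrak C}$, and
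\begin{equation}\label{interleave}
\tau_i\cap H_\kappa^{\mathfrak C}\ \s\ e``(\sigma_i\cap H_\kappa)\ \s\ \tau_{i+1}\qquad(i<\omega).
\end{equation}

Let $p\colon\sigma\to Y$ and $q\colon\tau\to Y'$ be the transitive collapses. Then $p=q\circ e$ on $\sigma\cap H_\kappa$. Hence $Y$ and $Y'$ have the same version $H$ of $H_\kappa$ and the same version of $\vec\kappa$, and $p(x)=q(z)$.

An $\omega$-sequence from $H$ lies in $Y$ exactly when its range is contained in some $p``\sigma_i$. It lies in $Y'$ exactly when its range is contained in some $q``\tau_i$. By \eqref{interleave} these conditions are equivalent. So $Y$ and $Y'$ have the same subsets of $p(\kappa)$. In both models every set is coded by such a subset and every well-founded code has a transitive collapse. Therefore $Y=Y'$. By Fact~\ref{sharps}(2) both predicates collapse to $Y^\#$. So the two collapsed structures are equal, and $x$ satisfies the same formulas in $\A$ as $z$ does in $\mathfrak C$.
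\end{proof}

\subsection{The representation theorem}

\begin{theorem}\label{representation}
Let $j\colon V\to M$ witness that $\delta$ is $\lambda$-supercompact, where $\lambda\ge2^\kappa$. Then, in $M$, every subset of $\Pk^k$ that is definable over $\A$ with parameters is $j(\delta)$-weakly homogeneous.
\end{theorem}
\begin{proof}
Note that $\A^M=\A$. By taking sections, it suffices to treat a set $A$ definable without parameters. Fix a normal fine ultrafilter $W$ on $\mathcal P_\delta(\Hk)$; it concentrates on $S$. For $x\in A$, $W^{2n+1}$-almost every tuple is a ladder for $x$. Let $\nu_n(x)$ be the distribution of its trace. This is a $\delta$-complete ultrafilter containing $(T_A)_{x,n}$.

The $\nu_n(x)$ form a countably complete tower. Indeed, given $E_n\in\nu_n(x)$, pull them back to sets $D_n\in W^{2n+1}$. Choose $\rho_0,\sigma_0,\rho_1,\dots$ recursively so that the sections of all the $D_n$ keep measure one. Then choose a single top model that completes the first $2n$ terms to a member of $D_n$, for every $n$.

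The trace of a ladder is a fixed function of $\sigma_0,\dots,\sigma_{n-1}$ and
$$F_x(\rho_0,\dots,\rho_n):=\big(\A_{\rho_n},\ c(x),\ \langle c``\rho_i\mid i<n\rangle,\ c\rest(\rho_n\cap H^n)\big).$$
All the $F_x$ take values in one set of size ${<}\kappa$. By Lemma~\ref{alternation}, $\{\nu_n(x)\mid x\in A\}$ has size ${<}\kappa$. So $\M_n:=\{j(\nu_n(x))\mid x\in A\}$ belongs to $M$ and has size ${<}\kappa$.

Let $T\in M$ consist of the pairs $(s,u)$ such that $(j(s),u)\in j(T_A)$ and, if $u$ is nonempty, the third entry of $u_0$ includes $j``\Pk^k$. If $x\in A$, then $\langle j(\nu_n(x))\mid n<\omega\rangle$ is a countably complete tower in $M$. It concentrates on the sets $T_{x,n}$, because $j(W)$ is fine and $2^\kappa<j(\delta)$. Conversely, if $x\in p[T]$, then Lemma~\ref{sandwich} applied in $M$ gives $j(x)\in j(A)$. So $x\in A$.
\end{proof}

\subsection{The invariance lemma}
Call $X\prec H_\chi$ \emph{good} if $\kappa\cup\{\vec\kappa\}\s X$ and $X$ is the union of countably many of its own elements, each of size ${<}\kappa$. Every member of $H_\chi$ lies in a good $X$. For a sequence $f$ of ordinals put $f^X(\xi):=\otp(X\cap f(\xi))<\kappa^+$.

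\begin{lemma}[Invariance]\label{invariance}
Suppose that $\lambda\ge\kappa$, $2^\lambda<\eta$, and every subset of $\Pk$ in $N$ is $\eta$-weakly homogeneous. Let $\chi$ be regular and sufficiently large. If $f\colon\gamma\to\lambda$ with $\gamma\le\kappa$, and $A\in N$ is a subset of ${}^\gamma\kappa^+$, then the truth value of ``$f^X\in A$'' is the same for all good $X\prec H_\chi$ containing $\lambda$, $f$ and $A$.
\end{lemma}
\begin{proof}
For a partial function $F$ from $\kappa$ to $\lambda$ let
$$y_F:=\{\langle\xi,\zeta,\zeta'\rangle\mid \xi<\gamma,\ F(\zeta)\le F(\zeta')<f(\xi)\}.$$
If $F$ is total, $y_F$ codes a sequence of prewellorderings of lengths $\otp(\ran(F)\cap f(\xi))$, and $y_F|n=y_{F\rest\kappa_n}$. Let $A^*$ be the set of codes for sequences of prewellorderings whose sequence of lengths is in $A$. Let $T$ be the disjoint union of $\eta$-weakly homogeneous trees for $A^*$ and its complement, with witnessing sets $\M_n$. Choose $k(n)>n$ with $|\M_n|\le\kappa_{k(n)}$.

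Consider the following game. In round $n\ge1$, player I plays $F_n\colon\kappa_n\to\lambda$ and $u_n\in Z^n$, extending his earlier moves, such that $(y_{F_n},u_n)\in T$ and $d_m\s\ran(F_n)$ whenever $k(m)\le n$. Then II plays a set $d_n\s\lambda$ of size ${\le}\kappa_n$. Player I wins if he can always move. The game is closed, hence determined.

\begin{claim}
II has no winning strategy.
\end{claim}
\begin{proof}[Proof of claim]
Suppose that $\tau$ is one, viewed as a total function of $(F_n,u_n)$. For $\nu\in\M_n$ the function $\tau(F_n,\cdot)$ has a constant value $\tau(F_n,\nu)$ on a set in $\nu$. The union $D_n$ of these values over $\nu\in\M_n$ has size ${\le}\kappa_{k(n)}$. So we can build $F=\bigcup_nF_n$ recursively, with $D_m\s\ran(F_n)$ whenever $k(m)\le n$. Now $y_F\in p[T]$. Take a countably complete tower $\vec\nu$ for $y_F$, and a thread $b$ with $b\rest n\in T_{y_F,n}$ and $\tau(F_n,b\rest n)=\tau(F_n,\nu_n)$. The moves $(F_n,b\rest n)$ defeat $\tau$.
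\end{proof}

By elementarity, each $X$ as in the statement contains such a game and a winning strategy for I. Write $X\cap\lambda=\bigcup_nd_n$ with $d_n\in X$ and $|d_n|\le\kappa_n$, and let II play the $d_n$. Every $F_n$ belongs to $X$, so $\ran(F)=X\cap\lambda$. Hence $f^X\in A$ if and only if the strategy's first move enters the tree for $A^*$. Any two such strategies, even for different choices of $T$, lie in a common good $X$. So they all give the same answer.
\end{proof}

\section{The partition theorem}\label{partition}

By Lemma~\ref{invariance}, all sequences of the form $\vec\lambda^X$ receive the same color. So we aim to realize each sequence of the correct type from some club as $\vec\lambda^X$. Towers of measures allow us to stretch a good hull to any height below $\kappa^+$. If we simply chose one tower for each height, however, the resulting club would have no reason to be in $N$. Most of the work goes into removing this choice.

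Let $j\colon V\to M$ be as in Theorem~\ref{representation}. The models $V$ and $M$ have the same $\Hk$, and so the same $N$. Fix a Woodin cardinal $\delta_0<\delta$. In an extension by a poset of size ${\le}\delta_0$, the cardinal $\delta$ is still supercompact and $j$ lifts, so Theorem~\ref{representation} applies there too. Replacing $V$ by $M$, we may therefore work in this section under the following assumptions in place of the supercompactness of $\delta$.

\begin{setup}\label{setup2}
$\delta_0<\kappa_0$ is Woodin and $\Omega>\kappa$ is supercompact. In $V$, and in every extension by a poset of size ${\le}\delta_0$, all subsets of $\Pk$ in $L(\Pk)$ are $\Omega$-weakly homogeneous.
\end{setup}

Fix $0<\alpha<\omega_1$. The ordinals $\ell<\omega\cdot\alpha$ will be called \emph{levels}. Since $V_\Omega\prec_{\Sigma_2}V$, we can choose an increasing sequence of inaccessibles $\eta_\ell<\Omega$ and trees $T_\ell$ on $\Pk\times Z_\ell$ such that:
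\begin{itemize}
\item there are infinitely many Woodin cardinals between $\kappa$ and $\eta_0$;
\item $p[T_\ell]$ is the set of codes for well-orderings of subsets of $\kappa$;
\item $T_\ell$ is $\eta_\ell^+$-weakly homogeneous, as witnessed by $\langle\M_n^\ell\mid n<\omega\rangle$, and $Z_\ell\in V_{\eta_{\ell+1}}$.
\end{itemize}
An \emph{$\ell$-tower} is a tower in $\prod_n\M^\ell_n$. Put $\lambda_i:=\sup_n\eta_{\omega\cdot i+n}$ for $i<\alpha$.

Throughout, $g$ is $\Col(\omega,\kappa)$-generic over $V$. We still write $\kappa^+$ for $(\kappa^+)^V=\omega_1^{V[g]}$. Every subset of $V$ that is countable in $V[g]$ is covered by a set of size $\kappa$ in $V$.

\subsection{Labels}
A \emph{block} is an ordinal-valued function $f\in V$ whose domain is some $\kappa_n$. Its \emph{pattern} is $\{(\xi,\xi')\mid f(\xi)\le f(\xi')\}\in H_\kappa$. A function on $\kappa$ in an extension of $V$ is \emph{local} if its restrictions to the $\kappa_n$ are blocks.

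For $\pi\colon{}^{<\omega}\omega\to H_\kappa^V$ in $V[g]$ consider the game $\mathcal H(\pi)$. In round $n$, player II plays a block $f_n\colon\kappa_n\to\kappa^+$ that extends her earlier moves and has pattern $\pi(k_0,\dots,k_{n-1})$. Then I plays $k_n<\omega$. Player I wins if II is ever unable to move. This game is open for I, so his winning positions have the usual ordinal ranks. His \emph{canonical move} at $(\langle k_0,\dots,k_{n-1}\rangle,f_n)$ is the least $k_n$ leading to a winning position of least possible rank, if there is one. If I wins $\mathcal H(\pi)$, then the canonical moves form a winning strategy.

Let $\Can$ be the set of pairs $((\dot\pi,q,p,k),f)\in\Hk$ such that the condition $q$ forces that $k$ is the canonical move at $(p,f)$ in $\mathcal H(\dot\pi)$. Ranks are absolute. Hence $\Can$ belongs to every transitive model of $\mathsf{ZF}^-$ that has $\Hk$ as an element, and in particular to $N$.

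Fix $\chi_0$ as in Lemma~\ref{invariance}, for $\lambda=\eta_1$. For a block $f$ with values in $\eta_1$ let $U_f$ be the set of $a\in\Hk$ such that $(a,f^X)\in\Can$ for some, equivalently every, good $X\prec H_{\chi_0}$ containing $\eta_1$, $a$ and $f$. The \emph{label} of $f$ is
$$\lab(f):=(\text{the pattern of }f,\ U_f).$$
There are fewer than $\eta_0$ labels.

Fix a much larger regular $\chi$ and a good $X_0\prec H_\chi$ containing all the objects chosen in $V$ so far, including the function $\lab$. Let $\Lambda$ be the set of labels that belong to $X_0$. For a block $f$ with values in $\kappa^+$, let $\mathsf L(f)$ be the label $(P,U)\in\Lambda$ such that $P$ is the pattern of $f$ and
$$U\cap X_0=\{a\in X_0\mid(a,f)\in\Can\}.$$
By elementarity there is at most one such label. If there is none, let $\mathsf L(f)$ be a fixed member of $\Lambda$. Once $\Lambda$ is indexed by $\kappa$, the function $\mathsf L$ is definable with parameters over $(\Hk,\in,\Can)$. By the definition of $U_f$, for good $X$ with $X_0\s X\prec H_\chi$,
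\begin{equation}\label{labels}
f\in X\text{ and }\lab(f)\in\Lambda\quad\Longrightarrow\quad\mathsf L(f^X)=\lab(f).
\end{equation}

\subsection{Stretching hulls}
For $P\s\bigcup_\ell Z_\ell$ let $X_0[P]$ be the set of values of functions in $X_0$ at finite tuples from $P$. This is an elementary substructure of $H_\chi^V$. For a thread $b$, or a sequence of threads $\vec b$, we write $X_0[b]$ and $X_0[\vec b]$ when $P$ is the set of their entries.

A \emph{term} is an ordinal-valued function in $X_0$ defined on $\prod_{\ell\in a}Z_\ell^n$, for some $n$ and some finite set $a$ of levels, called its \emph{support}. Enumerate the terms as $\langle F_\xi\mid\xi<\kappa\rangle$ so that, for each $m$, the first $\kappa_m$ of them involve only finitely many pairs $(a,n)$.

Let $\vec z=\langle z_\ell\mid\ell<\omega\cdot\alpha\rangle$, where each $z_\ell$ is an $\ell$-tower, possibly not in $V$. Let $\vec z(a,n)$ be the Fubini product of the $z_\ell(n)$ for $\ell\in a$, with lower levels quantified first. Write $\xi<_{\vec z}\xi'$ if $F_\xi<F_{\xi'}$ almost everywhere for such a product with $a$ and $n$ large enough. The restriction of $<_{\vec z}$ to $\kappa_m$ depends on finitely many ultrafilters. Once the ultrafilters are indexed by $\kappa$, this dependence is recorded by a single element of $\Hk$. We say that $\vec z$ is \emph{$\eta$-bounded} if there is a local $r\colon\kappa\to\eta$ such that $\xi<_{\vec z}\xi'$ implies $r(\xi)<r(\xi')$.

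A sequence $\vec b$, with $b^\ell\in Z_\ell^\omega$, is \emph{generic for $\vec z$} if $\langle b^\ell\rest n\mid\ell\in a\rangle$ belongs to every set in $X_0\cap\vec z(a,n)$, for all $a$ and $n$. We use the same terminology for a single tower $z$, and write $<_z$ for the order on the terms whose support is its level.

\begin{lemma}[Stretching]\label{stretching}\hfill
\begin{enumerate}
\item Suppose that each $b^\ell$ is a thread through all the sets in the ultrafilters $z_\ell(n)$ that lie in $X_0[\langle b^{\ell'}\mid\ell'<\ell\rangle]$. Then $\vec b$ is generic for $\vec z$. So, in $V$ or $V[g]$, every sequence of countably complete towers has a generic $\vec b$.
\item If $\vec b$ is generic for $\vec z$, then $X_0[\vec b]$ is good. Its ordinals are the values of the terms at $\vec b$, and they compare according to $<_{\vec z}$. Those below $\eta_{\ell+1}$ are values of terms with support contained in $\ell+1$.
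\item For every level $\ell$ and $\beta<\kappa^+$ there is a countably complete $\ell$-tower $z\in V$ such that $\beta$ embeds into the order $<_z$ on the terms with support $\{\ell\}$ and range in $\eta_{\ell+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first assertion follows by induction on $|a|$, taking sections at the last coordinate. For the second, each hull has size $\kappa<\eta_0$, so the threads can be chosen by recursion on $\ell$.

(2) Write $X_0$ as a countable union of its elements of size ${<}\kappa$. Evaluating the functions in one of these elements at a fixed finite part of $\vec b$ gives an element of $X_0[\vec b]$ of size ${<}\kappa$. This proves goodness. The second assertion is immediate. For the third, truncate the term at $\eta_{\ell+1}$. If the top level of its support is above $\ell$, then by completeness the term is almost everywhere constant in that coordinate. Hence it agrees almost everywhere with a term of smaller support, and we repeat.

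(3) Let $y$ code a well-ordering of type $\beta$, let $z$ be a countably complete $\ell$-tower with $(T_\ell)_{y,n}\in z(n)$, and let $b$ be generic for $z$. Since $H_\kappa\s X_0$, we have $b\rest n\in(T_\ell)_{y,n}$. Consider the triples $(s,u,\vec a)$, where $(s,u)\in T_\ell$ and $\vec a$ is a nonempty finite sequence from $\kappa_{|u|}$ that is descending in the relation coded by $s$. Order them by proper extension of both $(s,u)$ and $\vec a$. This order is well-founded, because $p[T_\ell]$ consists of well-orderings. Its rank function $\varrho$ belongs to $X_0$ and takes values below $\eta_{\ell+1}$.

For $\vec a$ descending in $y$, let $n(\vec a):=|\vec a|+\min\{m\mid\ran(\vec a)\s\kappa_m\}$. The map $\vec a\mapsto\varrho(y|n(\vec a),b\rest n(\vec a),\vec a)$ takes values in $X_0[b]\cap\eta_{\ell+1}$ and decreases under proper extension. So this set has order type at least $\beta$.
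\end{proof}

In $V[g]$, let $\mathcal R$ be the set of sequences $\langle\lab(f_n)\mid n<\omega\rangle$, where $f_0\s f_1\s\cdots$ are blocks $f_n\colon\kappa_n\to\eta_1$ in $X_0[b]$, and $b$ is generic for some countably complete $0$-tower $z$.

Each such block has the form $\Phi(b\rest m)$ with $\Phi\in X_0$. As there are fewer than $\eta_0$ labels, $\lab\circ\Phi$ is constant almost everywhere. Hence the label of the block lies in $\Lambda$ and is determined by $\Phi$ and $z(m)$. Whether one such block extends another is determined in the same way. Since $X_0$ is countable in $V[g]$, it follows that $\mathcal R\s{}^\omega\Lambda$ is projective in the set of countably complete $0$-towers.

Let $x\colon\kappa\to\beta$ be a surjection in $V$. An \emph{$x$-play} is a local function $f\colon\kappa\to\beta$ such that each $f``\kappa_n$ is contained in some $x``\kappa_m$. Only $\kappa$ many blocks occur in $x$-plays. We write $\mathsf L(f):=\langle\mathsf L(f\rest\kappa_n)\mid n<\omega\rangle$, and call $x$ \emph{fine} if it is forced that $\mathsf L(f)\in\mathcal R$ for every $x$-play $f$.

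\begin{lemma}\label{fine}
For every nonzero $\beta<\kappa^+$ there is a fine surjection $x\colon\kappa\to\beta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{stretching} there is, in $V$, a generic thread $b$ for a countably complete $0$-tower such that $X:=X_0[b]$ satisfies $\otp(X\cap\eta_1)\ge\beta$. As $X$ is good, we can choose $x$ so that each $x``\kappa_m$ is contained in the transitive collapse image of some $d\in X$ with $d\s\eta_1$ and $|d|<\kappa$. Every function from $\kappa_n$ to $d$ belongs to $X$, since there are fewer than $\kappa$ of them. So if $f$ is an $x$-play, then $f\rest\kappa_n=f_n^X$ for a chain of blocks $f_n\in X$. By \eqref{labels}, $\mathsf L(f)=\langle\lab(f_n)\mid n<\omega\rangle\in\mathcal R$.
\end{proof}

\subsection{A Solovay game}
Work in $V[g]$. Call $m\colon\kappa\to\kappa$ \emph{tame} if, for every $n$, both $m\cap(\kappa_n\times\kappa_n)$ and the function $\xi\mapsto\min\{k\mid m(\xi)<\kappa_k\}$ on $\kappa_n$ belong to $V$. Local functions into $\kappa$ are tame. The tame functions correspond to the branches of a tree in $V$ of size $\kappa$; the second piece of data makes totality a closed condition.

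The patterns in a sequence $t\in\mathcal R$ cohere and define a strict order $<_t$ on $\kappa$. For an $\ell$-tower $z$, write $t\preceq z$ if there is a tame $m$ such that each $F_{m(\xi)}$ has support $\{\ell\}$ and range in $\eta_{\ell+1}$, and $\xi<_t\xi'$ implies $m(\xi)<_zm(\xi')$. This relation is analytic.

\begin{lemma}\label{game}
For each level $\ell$ there is, in $V[g]$, a map $\mathsf S_\ell$ from ${}^\omega\Lambda$ to $\ell$-towers such that:
\begin{enumerate}
\item $\mathsf S_\ell(t)(n)$ depends only on $t\rest(n+1)$;
\item if $t\in\mathcal R$, then $\mathsf S_\ell(t)$ is countably complete and $t\preceq\mathsf S_\ell(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let two players alternate, the first producing $t\in{}^\omega\Lambda$ and the second an $\ell$-tower $z$. The second player wins if either $t\notin\mathcal R$, or $z$ is countably complete and $t\preceq z$. By Fact~\ref{MS} this game is determined. So it suffices to refute the existence of a winning strategy $\tau$ for the first player.

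Enumerate the second player's legal moves at each position by $\omega$. For $p\in{}^{<\omega}\omega$ let $t(p)$ be the label with which $\tau$ answers $p$, and let $\pi(p)$ be its pattern. For every $k\in{}^\omega\omega$ we have $\langle t(k\rest n)\mid n<\omega\rangle\in\mathcal R$. Fix a name $\dot\pi\in\Hk^V$ for $\pi$.

\begin{claim}
II has a winning strategy in $\mathcal H(\pi)$.
\end{claim}
\begin{proof}[Proof of claim]
Otherwise the canonical moves win for I. Let $f$ be a block with values in $\eta_1$, and let $X\prec H_{\chi_0}$ be a good hull in $V$ containing $\eta_1$, $f$ and $\dot\pi$. Then $k$ is the canonical move at $(p,f^X)$ if and only if $(\dot\pi,q,p,k)\in U_f$ for some $q\in g$. So this move depends only on $p$ and $\lab(f)$.

We define $k\in{}^\omega\omega$ by recursion. Given $k\rest n$, there are blocks $f_0\s\dots\s f_n$ with $\lab(f_i)=t(k\rest i)$, by the definition of $\mathcal R$. Take any such blocks and any such $X$ containing them. Inductively, $f_0^X,k_0,\dots,k_{n-1},f_n^X$ is a legal position in which I has made his canonical moves. Let $k_n$ be his next canonical move. It does not depend on the blocks or on $X$.

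Finally, $\langle t(k\rest n)\mid n<\omega\rangle\in\mathcal R$ is the sequence of labels of an infinite chain of blocks $f_n$. A single good $X\in V$ contains $\eta_1$, $\dot\pi$ and all the $f_n$. The moves $f_n^X$ then form an infinite run against I's winning strategy, which is absurd.
\end{proof}

Since I has only countably many finite sequences of moves, II's strategy uses countably many blocks. So all their values lie below some $\beta<\kappa^+$. By Lemma~\ref{stretching}(3) take $z\in V$ and $e\colon\beta\to\kappa$ in $V$ embedding $\beta$ into $<_z$ as stated there. Play $z$ against $\tau$, and let $t$ be the response. Feeding the corresponding $k\in{}^\omega\omega$ to II's strategy in $\mathcal H(\pi)$ gives a local $f\colon\kappa\to\beta$ inducing the order $<_t$. The local function $e\circ f$ witnesses $t\preceq z$. As $z$ is countably complete, $\tau$ loses.
\end{proof}

Fix a name for $\langle\mathsf S_\ell\mid\ell<\omega\cdot\alpha\rangle$. With labels and ultrafilters indexed by $\kappa$, we may take it in $\Hk$.

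\begin{lemma}[Boundedness]\label{boundedness}
If $x$ is fine, then there is $\eta<\kappa^+$ such that the following is forced: for every sequence $\langle f^\ell\mid\ell<\omega\cdot\alpha\rangle$ of $x$-plays, $\langle\mathsf S_\ell(\mathsf L(f^\ell))\mid\ell<\omega\cdot\alpha\rangle$ is $\eta$-bounded.
\end{lemma}
\begin{proof}
Work in $V[g]$. We choose countable sets $P_\ell\s Z_\ell$ by recursion on $\ell$. Given the earlier ones, for $\nu\in\bigcup_n\M_n^\ell$ let $E_\nu$ be the intersection of the countably many sets in $\nu\cap X_0[\bigcup_{\ell'<\ell}P_{\ell'}]$.

Consider the closed game in which I builds an $x$-play $f$ one block at a time, while II builds a thread $b$ with $b\rest n\in E_{\nu_n}$, where $\vec\nu=\mathsf S_\ell(\mathsf L(f))$. Suppose that I had a winning strategy. He has only countably many possible moves, so his answer to $b\rest n$ is constant for $\nu_n$-almost all $b\rest n$. These constant answers form an $x$-play. Its tower is countably complete, because $x$ is fine. A thread through the sets $E_{\nu_n}$ and the sets of constancy defeats the strategy. So II has a winning strategy. Let $P_\ell$ be the countable set of entries it uses.

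The ordinals in $X_0[\bigcup_\ell P_\ell]$ are covered by a set $D\in V$ of size $\kappa$. Given $x$-plays $f^\ell$, II's strategies produce threads $b^\ell\in P_\ell^\omega$. By Lemma~\ref{stretching}(1), $\vec b$ is generic for the sequence of towers. Let $r(\xi)$ be the position in $D$ of the value of $F_\xi$ at $\vec b$. Each $r\rest\kappa_n$ is computed in $V$ from a finite part of $\vec b$. So $r$ is local, and the sequence of towers is $\otp(D)$-bounded. By the $\kappa^+$-chain condition, one bound $\eta<\kappa^+$ works for all $g$.
\end{proof}

\subsection{The club}\label{club}
For nonzero $\beta<\kappa^+$ let $h(\beta)$ be the least $\eta$ for which some surjection $x\colon\kappa\to\beta$, fine or not, satisfies the conclusion of Lemma~\ref{boundedness}. By Lemmas~\ref{fine} and~\ref{boundedness}, $h(\beta)<\kappa^+$. This definition refers only to $\mathsf L$, to the name for the maps $\mathsf S_\ell$, to the record of the orders $<_{\vec z}$, and to forcing over $\Hk$ with $\Col(\omega,\kappa)$. Hence $h$ is definable with parameters over $(\Hk,\in,\Can)$. So is the club $C_0$ of nonzero limit ordinals below $\kappa^+$ that are closed under $h$.

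\begin{prop}\label{chang}
Let $s\in V$ be an $\alpha$-sequence from $C_0$ of the correct type. Let $G$ be generic for a poset of size ${<}\kappa$ that makes $(2^{\aleph_0})^V$ countable. Then in $V[G]$ there is a good $X$ such that $X_0\s X\prec H_\chi^V$ and $\otp(X\cap\lambda_i)=s(i)$ for all $i<\alpha$.
\end{prop}
\begin{proof}
In $V$, choose an increasing sequence $\langle\beta_\ell\mid\ell<\omega\cdot\alpha\rangle$ of nonzero ordinals with $\sup_n\beta_{\omega\cdot i+n}=s(i)$. This is possible because $s$ has the correct type. Let $x_\ell$ witness the value of $h(\beta_\ell)$, and let $x'_\ell\colon\kappa\to\beta_\ell$ be a fine surjection.

Fix $\ell$, and let $\mathcal X$ be the countable set consisting of $x'_\ell$ and all $x_{\ell'}$ with $\ell'\ge\ell$. Classify the ordinals $\zeta<\beta_\ell$ by the function $x\mapsto\min\{m\mid\zeta\in x``\kappa_m\}$ on $\mathcal X$. In $V$ this splits $\beta_\ell$ into at most $2^{\aleph_0}$ pieces, each of size ${<}\kappa$. In $V[G]$ there are only countably many pieces. So there is a local surjection $f^\ell\colon\kappa\to\beta_\ell$ in $V[G]$ such that each $f^\ell``\kappa_n$ is contained in finitely many pieces. It is an $x$-play for every $x\in\mathcal X$.

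Collapse $\kappa$ to $\omega$ over $V[G]$. The resulting model has the form $V[g]$. There, put $z_\ell:=\mathsf S_\ell(\mathsf L(f^\ell))$. As $f^\ell$ is an $x'_\ell$-play, $z_\ell$ is countably complete and $\mathsf L(f^\ell)\preceq z_\ell$. We obtain the following objects in $V[g]$:
\begin{enumerate}[label=(\alph*)]
\item a sequence $\vec z$ of towers, and a sequence $\vec b$ generic for it;
\item tame maps $m_\ell$ into the indices of terms with support $\{\ell\}$ and range in $\eta_{\ell+1}$, such that $f^\ell(\xi)<f^\ell(\xi')$ implies $m_\ell(\xi)<_{\vec z}m_\ell(\xi')$;
\item local maps $r_\ell\colon\kappa\to h(\beta_\ell)$ that preserve $<_{\vec z}$ on the indices of terms with support contained in $\ell+1$.
\end{enumerate}
For (c), note that $f^{\ell'}$ is an $x_\ell$-play for all $\ell'\le\ell$. Use any $x_\ell$-play at the levels above $\ell$, and apply the definition of $h(\beta_\ell)$. The order on the terms in question does not depend on those higher levels.

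The objects in (a)--(c) are given by countably many pieces, all in $V$. Each requirement on them is a conjunction of conditions on finitely many pieces. So they form a branch through a tree that belongs to $V[G]$. By absoluteness, objects satisfying (a)--(c) exist in $V[G]$.

Take such objects and put $X:=X_0[\vec b]$. By Lemma~\ref{stretching}(2), $X$ is good and
$$\beta_\ell\le\otp(X\cap\eta_{\ell+1})\le h(\beta_\ell)\qquad(\ell<\omega\cdot\alpha).$$
For $\ell=\omega\cdot i+n$ we have $h(\beta_\ell)<s(i)$. Taking the supremum over $n$ gives $\otp(X\cap\lambda_i)=s(i)$.
\end{proof}

The hull $X$ exists only in an extension. To return to $V$, we move the coloring into that extension by a generic embedding. The next theorem implies Main Theorem~\ref{main1}.

\begin{theorem}\label{definableclub}
For every $\mathbf c\colon[\kappa^+]^\alpha\to\kappa$ in $N$ there is a club $C\s\kappa^+$, definable with parameters over $(\Hk,\in,\Can)$, such that $\mathbf c$ is constant on the sequences from $C$ of the correct type.
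\end{theorem}
\begin{proof}
Let $G$ be generic for $\mathbb Q:=\mathbb Q_{<\delta_0}$ and let $i\colon V\to M_G$ be as in Fact~\ref{tower}. Counting functions shows that $i(\kappa_n)<\kappa$. Hence $i(\kappa)=\kappa$ and $i(\kappa^+)=\kappa^+$. Since $M_G$ is closed under $\omega$-sequences, $\Pk^{M_G}$ consists of those $y\s\kappa$ in $V[G]$ all of whose initial segments $y|n$ lie in $H_\kappa^{M_G}$. So this set belongs to $L(\Pk)^{V[G]}$, and therefore so does $i(\mathbf c)$.

Carry out the preceding construction in $V$, with $\chi$ large enough for Lemma~\ref{invariance} in every $\mathbb Q$-extension, and with $\mathbb Q$ and a name for $i(\mathbf c)$ in $X_0$. Let $h'(\xi)<\kappa^+$ be the supremum of the values that conditions can force for $i(\xi)$. If $y\s\kappa$ codes $\xi$, then $\bigcup_ni(y|n)$ codes $i(\xi)$. So $h'$ is definable over $\Hk$ from a name for $i\rest H_\kappa$. Let $C$ be the set of points of $C_0$ that are closed under $h'$.

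Let $s\in V$ be a sequence from $C$ of the correct type. Its entries have cofinality $\omega$ and are closed under $i$, so $i(s)=s$. Take $X\in V[G]$ as in Proposition~\ref{chang}. Since $\mathbb Q\cup\{\mathbb Q\}\s X$, the structure $X[G]$ is a good elementary substructure of $H_\chi^{V[G]}$ with the same ordinals as $X$. It contains $\vec\lambda$, $i(\mathbf c)$ and all the color classes of $i(\mathbf c)$, and $\vec\lambda^{X[G]}=s$. By Lemma~\ref{invariance} in $V[G]$, the value
$$i(\mathbf c)(\vec\lambda^{X[G]})=i(\mathbf c)(i(s))=i(\mathbf c(s))$$
does not depend on $s$. Hence neither does $\mathbf c(s)$.
\end{proof}

\section{Applications}\label{applications}

\subsection{The partition property under $I_0$ and at $\aleph_\omega$}

\begin{proof}[Proof of Main Theorem~\ref{main2}]
(1) Suppose that $(*)_\kappa$ fails in $L(V_{\kappa+1})$. Choose $\eta<\Theta$ as in Fact~\ref{cramer}, so large that $L_\eta(V_{\kappa+1})$ contains a counterexample and a transitive model of $\mathsf{ZF}^-$ having $\Hk$ as an element. Such models exist below $\Theta$, because $L_\Theta(V_{\kappa+1})$ satisfies $\mathsf{ZF}^-$ and has elementary submodels of the form $L_\theta(V_{\kappa+1})$ with $\theta<\Theta$.

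By elementarity, $L_{\bar\eta}(V_{\bar\kappa+1})$ contains a coloring $\bar{\mathbf c}$ for which it has no club as in $(*)_{\bar\kappa}$. It also contains a transitive model $Y$ of $\mathsf{ZF}^-$ with $H_{\bar\kappa^+}\in Y$. Now $V_\kappa\models\mathsf{ZFC}$, and the critical points in Fact~\ref{cramer} are supercompact in $V_\kappa$. So Theorem~\ref{definableclub} applies inside $V_\kappa$ to $\bar\kappa$ and $\bar{\mathbf c}$. The resulting club is definable over $(H_{\bar\kappa^+},\in,\Can)$, so it belongs to $Y$. This is a contradiction.

\smallskip

(2) Assume $\mathsf{GCH}$, let $\delta$ be supercompact, and put $\kappa:=\delta^{+\omega}$. Let $G$ be generic for $\Col(\omega_1,{<}\delta)$, so that $\kappa$ is the $\aleph_\omega$ of $V[G]$ and is still a strong limit. No $\omega$-sequences are added. Hence $\Pk^V$ is definable in $L(\Pk)^{V[G]}$ from $H_\kappa^V$. It follows that $L(\Pk)^{V[G]}=N[G]$.

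Let $\dot{\mathbf c}\in N$ name a coloring. For each condition $p$, color $s$ by the value that $p$ forces for $\dot{\mathbf c}(s)$, with an extra color if $p$ forces no value. Theorem~\ref{definableclub} gives a club $C_p$ for this coloring. The $\delta$ many defining formulas and parameters form one element of $\Hk$, so $C:=\bigcap_pC_p$ belongs to $N$. If $p\in G$ decides the color of one sequence from $C$ of the correct type, then it gives that color to all of them.
\end{proof}

It is known that countable exponents are best possible here (see \cite{Cra17}). We include a proof.

\begin{prop}\label{optimal}
For any uncountable strong limit $\kappa$, there is a coloring of $[\kappa^+]^{\omega_1}$ in $L(\Pk)$, with fewer than $\kappa$ colors, that has no homogeneous set of order type $\omega_1$.
\end{prop}
\begin{proof}
For $f\colon\omega_1\to\kappa^+$ and uncountable $S\s\omega_1$, let $\|f\|_S$ be the Galvin--Hajnal rank of $f$ modulo the countable subsets of $S$. Put $\|f\|:=\|f\|_{\omega_1}$. The rank on a countable union of uncountable sets is the minimum of the ranks on those sets. So the sets $S$ that are countable or satisfy $\|f\|_S>\|f\|$ form a proper $\sigma$-ideal. Color $f$ by this ideal.

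Suppose that $e$ enumerates a homogeneous set of order type $\omega_1$, with color $I$. By Ulam's theorem there is $S$ such that neither $S$ nor its complement $S'$ is in $I$. For $\xi\in S$ let $f(\xi):=e(2\cdot\xi+1)$ and $f'(\xi):=e(2\cdot\xi)$. For $\xi\in S'$ exchange the two values. Then
$$\|f\|=\|f\|_S>\|f'\|_S=\|f'\|_{S'}>\|f\|_{S'}=\|f\|,$$
which is absurd.
\end{proof}

\subsection{Generic absoluteness}
We return to Setup~\ref{setup1}. The following notion is close to the one used by Woodin in \cite{Woo}.

\begin{definition}\label{goodforcing}
A poset is \emph{$\kappa$-good} if it adds no bounded subsets of $\kappa$ and, for every $f\colon\kappa\to V$ in the extension, there is a sequence $\langle B_n\mid n<\omega\rangle$ in the extension with $\bigcup_nB_n=\kappa$ and $f\rest B_n\in V$ for all $n$.
\end{definition}

By \cite[Lemma~3.3]{DPT}, $\Sigma$-Prikry forcings with $\sup(\Sigma)=\kappa$ are $\kappa$-good.

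\begin{lemma}\label{covering}
Let $T$ be $\eta$-weakly homogeneous with $p[T]=\Pk^k$, and let $G$ be generic for a $\kappa$-good poset of size ${<}\eta$. Then $p[T]=\Pk^k$ holds in $V[G]$.
\end{lemma}
\begin{proof}
Put $\M:=\bigcup_n\M_n$. For $\nu\in\M_{n+1}$ let $\nu^-\in\M_n$ be its projection, and let $k_\nu$ be the natural map from the ultrapower of $V$ by $\nu^-$ to the ultrapower by $\nu$. A \emph{barrier} for $x$ is a map $r\colon\M\to\mathrm{Ord}$ such that $r(\nu)<k_\nu(r(\nu^-))$ whenever $\nu\in\M_{n+1}$ and $T_{x,n+1}\in\nu$. In $V$ no $x$ has a barrier, since the direct limit along a countably complete tower is well-founded.

Suppose that $x\in V[G]$ is not in $p[T]$. For $\nu\in\M_n$ with $T_{x,n}\in\nu$, the rank function of the well-founded tree $\bigcup_mT_{x,m}$ agrees $\nu$-almost everywhere with a function in $V$. Let $r(\nu)$ be the ordinal this function represents, and let $r(\nu):=0$ for all other $\nu$. Then $r$ is a barrier for $x$.

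By goodness there is $e\colon\M\to\omega$ such that the restriction of $r$ to each fiber of $e$ is in $V$. Since $\M_{\le n}:=\bigcup_{m\le n}\M_m$ has size ${<}\kappa$, each triple
$$\big(x|n,\ \ e\rest\M_{\le n},\ \ r\rest\{\nu\in\M_{\le n}\mid e(\nu)\le n\}\big)$$
belongs to $V$. Consider the tree, in $V$, of all triples of this shape that satisfy the barrier inequalities wherever they are defined, with a suitable bound on the ordinals. It has a branch in $V[G]$, hence one in $V$. That branch gives some $x'\in V$ with a barrier, a contradiction.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main3}]
Choose $j\colon V\to M$ as in Theorem~\ref{representation}, with $\lambda$ much larger than the poset. The poset is $\kappa$-good in $M$, and $M[G]$ and $V[G]$ have the same $\Hk$. So we may work in $M$. Thus we may assume that every member of the family $\mathcal D$ of relations on $\Pk$ definable over $\A$ with parameters is $\eta$-weakly homogeneous, for some $\eta$ above the size of the poset.

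Let $T$ and $T'$ be such trees for $A\in\mathcal D$ and its complement. Their projections remain disjoint in $V[G]$, by absoluteness. They remain complementary, by Lemma~\ref{covering} applied to their union. Hence $A^G:=p[T]^{V[G]}$ does not depend on the choice of $T$, and $A^G\cap V=A$. Using the obvious trees, we see that $A\mapsto A^G$ commutes with complements, finite unions, projections, and preimages under coordinate maps. It also sends a closed relation to the closed relation with the same definition. By induction on formulas,
$$(\Pk^V,A)_{A\in\mathcal D}\ \prec\ (\Pk^{V[G]},A^G)_{A\in\mathcal D}.$$

Inclusion is a closed relation, and so is ``$\langle\xi,\zeta\rangle\in z$ for all $\xi\in x$ and $\zeta\in y$''. With these two relations, $\Pk$ interprets $\Hk$ by the same formulas in both models. Therefore $(\Hk^V,\in,(\Hk^V)^\#)\prec(\Hk^{V[G]},\in,S)$ for some $S$. By Fact~\ref{sharps}(3), $S$ is the sharp of $\Hk^{V[G]}$. Every element of $L(\Pk)^V$ is given by a term in indiscernibles and members of $\Hk^V$. Evaluating the same terms in $L(\Pk)^{V[G]}$, at the corresponding indiscernibles, defines the required embedding.
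\end{proof}

Two questions are not settled by these methods. One is whether the club filter of $L(\Pk)$ can be an ultrafilter on every uncountable cofinality below $\kappa^+$, as Woodin's full Ultrafilter Axiom demands. The other is whether Main Theorem~\ref{main3} holds for every forcing that adds no bounded subsets of $\kappa$.

\end{document}
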